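\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\def\MA{\mathrm{MA}}
\def\Ent{\mathrm{Ent}}
\def\Ric{\mathrm{Ric}}
\def\tr{\mathrm{tr}}
\def\osc{\mathrm{osc}\,}
\def\NA{\mathrm{NA}}
\def\cE{\mathcal{E}^1}
\def\cY{\mathcal{Y}}
\def\cL{\mathcal{L}}
\def\cK{\mathcal{K}}
\def\e{\varepsilon}
\def\f{\varphi}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{About constant scalar curvature K\"ahler metrics on log canonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that coercivity of the Mabuchi functional implies the existence of a constant scalar curvature K\"ahler metric on every compact K\"ahler log canonical pair. For polarized pairs with finite non-klt locus, we prove that coercivity is equivalent to uniform K-stability.
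\end{abstract}

Consider a compact normal K\"ahler variety $X$ and an effective $\mathbb Q$-divisor $B$ such that $K_X+B$ is $\mathbb Q$-Cartier. A stable K\"ahler class is expected to contain a constant scalar curvature K\"ahler (cscK) metric with cone angle $2\pi(1-b)$ along each component of $B$ of coefficient $b$. J.~Keller \cite{Kel} built such metrics on projective bundles over a curve and predicted their relation with log K-stability. Much of the general picture has been established since. For $X$ smooth, X.~Chen and J.~Cheng \cite{CC} showed that coercivity of the Mabuchi functional gives a cscK metric, and K.~Zheng \cite{Zhe} treated positive cone angles. After the work of C.~Li \cite{Li}, S.~Boucksom--M.~Jonsson \cite{BJ} and T.~Darvas--K.~Zhang \cite{DZ}, A.~Trusiani \cite{Tru} identified coercivity with uniform K-stability. For varieties with Kawamata log terminal (klt) singularities, existence was obtained under extra assumptions in \cite{PTT,BJT,PT} and recently in general by Y.~Liu \cite{Liu}, while Y.~Fang, J.~Han and M.~Xia \cite{FHX} related coercivity to stability.

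However, K-stability does not force the singularities to be klt. By Y.~Odaka's theorem \cite{Oda,BHJ1}, it only forces them to be \emph{log canonical}. This larger class contains the cusps ($b=1$) and the normalized limits of canonically polarized manifolds. It also appears when K-semistable manifolds break into pieces \cite{TZ}. The only general existence theorem that we know for it is the one of R.~Berman and H.~Guenancia \cite{BG}, for K\"ahler--Einstein metrics in the class $K_X+B$. See \cite{Auv,Xiao} for the Mabuchi functional with cusps on a smooth manifold.

In this paper we extend the existence theorem of Chen and Cheng to all log canonical pairs and all K\"ahler classes (Theorem \ref{main}). We then deduce existence from uniform K-stability when the non-klt locus is finite (Theorem \ref{ytd}), in particular for all normal $\mathbb Q$-Gorenstein surfaces. The difficulty is that the natural volume form has infinite mass. There is no $\alpha$-invariant, the solutions are unbounded in general, and energy can escape into the non-klt locus. We damp the volume form. This destroys the convexity of the Mabuchi functional, but the large part of the error has a favourable sign (Section \ref{almost}). The damping is removed thanks to estimates that do not use the finiteness of the mass (Section \ref{est}), and the escaping energy is handled by a concentration argument (Section \ref{limit}).

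\medskip
\noindent{\bf Conventions}: $n=\dim X\geq2$ and $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. We fix a K\"ahler form $\omega$ on $X$ of volume $V$, and write $\omega_u=\omega+dd^cu$, $\MA(u)=V^{-1}\omega_u^n$, $\tr_u=\tr_{\omega_u}$ and $\Delta_u=\tr_u dd^c$. Pull-backs to a resolution are omitted. We use freely the space $\cE$ of finite energy potentials, its distance $d_1$, which defines the strong topology, and its psh geodesics; see \cite{BBEGZ} and \cite[\S1.2]{BJT}. The largest $\omega$-psh function below given functions is denoted $P(\cdot)$.

\section{Log canonical cscK metrics and a priori estimates}

\subsection{Definition of a cscK metric on a log canonical pair}

Let $U=X_{\rm reg}\setminus\mathrm{Supp}\,B$. Fix a projective resolution $\pi:Y\to X$, isomorphic over $U$, such that $Y\setminus U=\bigcup D_i$ has simple normal crossings, and write
$$K_Y+\sum a_iD_i=\pi^*(K_X+B).$$
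We always assume that $(X,B)$ is log canonical, that is $a_i\leq1$. The non-klt locus $Z\subset X$ is the image of the $D_i$ with $a_i=1$. Note that $D_i$ is exceptional if $a_i<0$. Choose defining sections $s_i$, hermitian metrics of curvature $\Theta_i$ with $|s_i|<1$, and numbers $c_i>0$, such that
$$\omega_Y=\omega-\sum c_i\Theta_i\ \text{ is K\"ahler},\qquad \rho=\sum c_i\log|s_i|^2\leq-1 .$$
Thus $\rho$ is $\omega$-psh and $\omega+dd^c\rho=\omega_Y$ on $U$.

A smooth metric on $-(K_X+B)$, of curvature $\theta$, defines a volume form $\mu$ on $U$ with $\Ric\,\mu=\theta$. We have $\mu=\prod|s_i|^{-2a_i}dV$ for a smooth volume form $dV$ on $Y$. The mass of $\mu$ is infinite if $Z\neq\emptyset$, but we can scale $\mu$ so that
$$\mu_*=|\rho|^{-n-1}\mu$$
is a probability measure. For a closed $(1,1)$-form $\eta$ we put $\bar\eta=nV^{-1}\int\eta\wedge\omega^{n-1}$, and $\hat s=\bar\theta$.

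\begin{definition}\label{def}
Let $\f\in\cE$. We say that $\omega_\f$ is a cscK metric of $(X,B)$ if it is a smooth K\"ahler metric of scalar curvature $\hat s$ on $U$, and if $F=\log(\MA(\f)/\mu)$ satisfies, for every $\delta>0$,
\begin{equation}\label{growth}
|\f|+|F|\leq\delta|\rho|+C_\delta .
\end{equation}
\end{definition}

By \eqref{growth}, the volume form has exactly the exponents of $\mu$ along every $D_i$. This is the sense in which the cone angles, zero included, are prescribed.

\subsection{Definition of the Mabuchi functional}

Let $E$ be the Monge--Amp\`ere energy, with $E'=\MA$ and $E(0)=0$. It is concave. Put
$$E_\eta(u)=\frac1V\sum_{j=0}^{n-1}\int u\,\eta\wedge\omega_u^j\wedge\omega^{n-1-j},\quad J_\eta=E_\eta-\bar\eta E,\quad \|u\|=1+\sup u-E(u).$$
Recall that $J_\omega\geq\frac1n\|\cdot\|-C$, and that $|J_\eta|\leq CA\|\cdot\|$ if $-A\omega\leq\eta\leq A\omega$.

We use the same notation for the forms $\omega_\e=\omega+\e\omega_Y$. The following facts hold uniformly in $\e\in[0,1]$, for finite energy potentials with $\sup u=\sup v=0$.
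\begin{enumerate}
\item[(P1)] If $\MA(u)=f\,dV$ with $f$ bounded in $L^p$, $p>1$, then $u$ is uniformly bounded \cite{EGZ,DP}.
\item[(P2)] For $b\geq1$ one has $E(P(bu))\geq-Cb^{n+1}\|u\|$, because $\MA(P(bu))\leq b^n\mathbf 1_{\{P(bu)=bu\}}\MA(u)$, see \cite{DGL}. By Skoda's uniform integrability theorem on $Y$, it follows that $\int e^{-\alpha u}dV\leq C(\alpha,\|u\|)$ for \emph{every} $\alpha>0$.
\item[(P3)] $\int|v|\,\MA(u)\leq C\|u\|\,\|v\|^{1/2}$. This follows from $E(tv)\leq E(u)+\int(tv-u)\MA(u)$ and $E(tv)\geq-Ct-Ct^2\|v\|$, with $t=\|v\|^{-1/2}$.
\item[(P4)] $\int|\rho|\,\MA(u)\leq C+n\,\osc u$ (Chern--Levine--Nirenberg).
\end{enumerate}
Applying (P4) to $\max(u,-k)$ with $k^2=R\|u\|$, we get for $R\geq1$
\begin{equation}\label{tight}
\MA(u)\{\rho\leq-R\}\leq C\,(\|u\|/R)^{1/2}.
\end{equation}
Averaging potentials extends this to mixed Monge--Amp\`ere measures. So, for potentials of bounded norm, no mass escapes from $U$. For $\e=0$ we also need the following.
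\begin{enumerate}
\item[(P5)] $\MA(P(u,v))\leq\mathbf 1_{\{P(u,v)=u\}}\MA(u)+\mathbf 1_{\{P(u,v)=v\}}\MA(v)$ for all $u,v\in\cE$ \cite[Lemma 3.7]{DDL}.
\item[(P6)] Let $a=2^{-n}$ and $I(u,v)=\int(u-v)(\MA(v)-\MA(u))$. In the $d_1$-ball of centre $0$ and radius $R\geq1$,
$$\int|u-v|\,\omega_{w_1}\wedge\dots\wedge\omega_{w_n}\leq Cd_1(u,v)^aR^{1-a},$$
and $d_1(u,v)\leq C+CI(u,v)^aR^{1-a}$ if $\sup u=\sup v=0$. See the H\"older estimates of \cite[\S1.2]{BJT} and their proof.
\end{enumerate}

Let $\Ent(u)\in[0,\infty]$ be the entropy of $\MA(u)$ relative to $\mu_*$. The entropy relative to $\mu$ and the Mabuchi functional are
$$H(u)=\Ent(u)-(n+1)\int\log|\rho|\,\MA(u),\qquad M=H-J_\theta .$$
By \eqref{tight}, the last integral is at most $C+C\log\|u\|$, and on sets of bounded norm it is continuous for the weak convergence of $\MA(u)$. Hence $M$ is strongly lower semicontinuous and $M\geq-C\|\cdot\|$. Another choice of $\theta$ changes $M$ by a constant. We say that $M$ is \emph{coercive} if $M\geq\sigma\|\cdot\|-C$ for some $\sigma>0$.

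Call $v$ \emph{regular} if $\MA(v)$ is a smooth positive volume form on $Y$, and \emph{truncated} if $\MA(v)$ has bounded density and compact support in $U$. Such potentials are bounded by (P1). A regular $v$ is the locally uniform limit on $U$ of uniformly bounded K\"ahler potentials $v_\e$ for $\omega_\e$ having the same Monge--Amp\`ere measure \cite[\S5]{BEGZ}.

\begin{lemma}\label{dense}
Every $u\in\cE$ with $M(u)<\infty$ is a strong limit of truncated potentials, and also of regular potentials, along which $M$ converges to $M(u)$.
\end{lemma}
\begin{proof}
Write $\nu=\MA(u)=f\mu_*$. Let $\nu_k=b_k\min(f,k)\mathbf 1_{\{\rho\geq-k\}}\mu_*$ have mass one, so that $b_k\to1$. Then $H$ converges by dominated convergence. The energy $E^*(\nu)=\sup_{\sup v=0}(E(v)-\int v\,d\nu)$ is lower semicontinuous in $\nu$. Moreover $\nu_k\leq b_k\nu$ and (P3) give $\limsup E^*(\nu_k)\leq E^*(\nu)$. So the potentials converge strongly \cite[Proposition 2.6]{BBEGZ}. Next, approximate $\nu_k/dV$ almost everywhere by uniformly bounded smooth positive densities. The potentials converge strongly by (P1), and $H$ converges by dominated convergence.
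\end{proof}

\subsection{Estimates for a regularized equation}\label{est}

Let $\rho_\e$ be a regularized maximum of $\rho$ and $-1/\e-1$. It is smooth and $\omega$-psh, and $\rho\leq\rho_\e\leq\max(\rho,-1/\e)$. Put
$$\mu_{\gamma,\e}=e^{\gamma\rho_\e}\prod(|s_i|^2+\e)^{-a_i}dV .$$
For a fixed large $m_0$ we have $\mu_{\gamma,\e}\leq Ce^{-m_0\rho}dV$. Since $a_i\leq1$, for fixed $\gamma>0$ the density of $\mu_{\gamma,\e}$ is bounded in some $L^p$, $p>1$, uniformly in $\e$.

For $\gamma,\e\in(0,1]$ and a closed form $\eta$, we consider on $(Y,\omega_\e)$ the system
\begin{equation}\label{sys}
\MA(\f)=e^F\mu_{\gamma,\e},\qquad\Delta_\f F=\tr_\f\eta-\bar\eta,\qquad\sup\f=0,
\end{equation}
and the quantity
$$Q=\int\big(|F|^{1/3}+|\f|\big)\MA(\f).$$

\begin{proposition}\label{apriori}
Let $\eta$ vary in a $C^\infty$-bounded set with $-A\omega_\e\leq\eta\leq A\omega_\e$. The smooth solutions of \eqref{sys} with $Q\leq Q_0$ have the following properties.
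\begin{enumerate}
\item[(i)] Uniformly in $\gamma$ and $\e$, they satisfy \eqref{growth}, they are bounded in $C^\infty_{\rm loc}(U)$, and $\omega_\f$ is locally equivalent to $\omega_Y$ on $U$.
\item[(ii)] For fixed $\gamma$, uniformly in $\e$, $\f$ is bounded in $L^\infty$ and $\MA(\f)/dV$ is bounded in some $L^p$, $p>1$.
\item[(iii)] For fixed $\gamma$ and $\e$, they are bounded in $C^\infty(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Steps 1, 4 and 5 adapt arguments of \cite{CC}. Step 2 is a version of an estimate of Di Nezza and Lu \cite{DL}. Note that $\|\f\|\leq1+Q_0$.

\emph{Step 1: an auxiliary potential.} Let $\Lambda=2(2A+1)^n$. Choose a smooth $\chi:Y\to[0,1]$ equal to $0$ where $|F|^{1/3}+|\f|\leq\Lambda Q_0$, and to $1$ where $|F|^{1/3}+|\f|\geq2\Lambda Q_0$. Then $b=\int(1+\Lambda\chi)\MA(\f)$ lies in $[1,2]$. By Yau's theorem we can solve
$$\MA(\psi)=b^{-1}(1+\Lambda\chi)\MA(\f),\qquad\sup\psi=0 .$$
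By (P3), $\|\psi\|\leq C\|\psi\|^{1/2}$, so $\|\psi\|\leq C$. The arithmetic-geometric inequality gives
$$\Delta_\f\big(F-(A+1)\f+\psi\big)\geq n\Big(\frac{1+\Lambda\chi}2\Big)^{1/n}-n(2A+1).$$
At a maximum point we thus have $\chi<1$, so $F$ and $\f$ are bounded there. Hence
\begin{equation}\label{upper}
F\leq C-\psi .
\end{equation}
Together with (P2) and (P1), this proves (ii).

\emph{Step 2: lower bounds for $\f$ and $\psi$.} Let $u$ be $\f$ or $\psi$. By \eqref{upper}, $\MA(u)\leq Ce^{-\psi-m_0\rho}dV$. Let $\delta\leq1/2$ and $\alpha=m_0/\delta$, and solve $\MA(w)=c\,e^{-\alpha u-\psi}dV$, $\sup w=0$. By (P2) and (P1), $|\log c|+|w|\leq C_\delta$. The function $u-\delta\rho-w/2$ attains its minimum at a point of $U$. There $\omega_u\geq\omega_w/2$, so $e^{-\alpha u}\leq C_\delta e^{-m_0\rho}$, that is $u-\delta\rho\geq-C_\delta$. Therefore $u\geq\delta\rho-C_\delta$ everywhere, and $F\leq\delta|\rho|+C_\delta$ by \eqref{upper}.

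\emph{Step 3: lower bound for $F$.} Let $(A+3)\delta\leq1$ and solve $\MA(w)=c\,\mu_{\gamma+\delta,\e}$, $\sup w=0$. Again $|\log c|+|w|\leq C_\delta$. On $U$,
$$\Delta_\f\big(F+(A+2)\f-w-(A+3)\delta\rho\big)\leq C-n\big(c\,e^{\delta\rho_\e-F}\big)^{1/n}.$$
At a minimum point $F\geq\delta\rho-C_\delta$, so the minimum is bounded below by Step 2. Thus $F\geq(A+3)\delta\rho-C_\delta$, and \eqref{growth} is proved.

\emph{Step 4: integral bounds for the metric.} Put $\hat\omega=(1+\e)\omega_Y$, with Laplacian $\hat\Delta$, and $\f'=\f-\rho\geq|\rho|/2-C$. On $U$ we have $\omega_\f=\hat\omega+dd^c\f'$ and $\omega_\f^n=e^{F+h}\hat\omega^n$. Here $|h|\leq C|\rho|$, and $|\hat\Delta h|\leq Ce^{-m_0\rho}$ if $m_0$ was chosen large. Let $u=\tr_{\hat\omega}\omega_\f$ and $v=\tr_\f\hat\omega$. For $p\geq3$ put
$$w=u\,e^{-(p+1)F-\lambda\f'},\qquad\Gamma=pF+\lambda\f'-h .$$
We have $\Delta_\f F\leq C(1+v)$ and $\Delta_\f\f'=n-v$. So for $\lambda$ large the Aubin--Yau inequality gives
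$$\Delta_\f\log w\geq u^{-1}\hat\Delta(F+h)+v-C .$$
By \eqref{growth}, we can also choose $\lambda$ so that $\Gamma\geq-C$ and $u^{-1}e^{-m_0\rho}\leq Cw^{-1}$. Since $p\hat\Delta(F+h)=\hat\Delta\Gamma-\lambda(u-n)+(p+1)\hat\Delta h$, we obtain
$$\Delta_\f\log w\geq(pu)^{-1}\hat\Delta\Gamma+v-C-Cw^{-1}.$$
Multiply by $w^p\omega_\f^n=u\,w^{p-1}e^{-\Gamma}\hat\omega^n$ and integrate. There are no boundary terms, because $w$ and $e^{-\Gamma}$ are products of $e^{\lambda\rho}$ with smooth functions on $Y$. The left side gives $-p\int w^{p-2}|\nabla w|_\f^2\omega_\f^n$. On the right, integration by parts and $|\nabla w|^2_{\hat\omega}\leq u|\nabla w|_\f^2$ give
\begin{align*}
\int w^{p-1}e^{-\Gamma}\hat\Delta\Gamma\,\hat\omega^n&=\int e^{-\Gamma}\big(w^{p-1}|\nabla\Gamma|_{\hat\omega}^2-(p-1)w^{p-2}\langle\nabla w,\nabla\Gamma\rangle_{\hat\omega}\big)\hat\omega^n\\
&\geq-\frac{(p-1)^2}4\int w^{p-2}|\nabla w|^2_\f\,\omega_\f^n .
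\end{align*}
Hence $\int vw^p\omega_\f^n\leq C\int(w^p+w^{p-1})\omega_\f^n$. As $v^{n-1}\geq ue^{-F-h}=we^\Gamma\geq w/C$, this bounds $\int w^p\omega_\f^n$. So $u$ is bounded in $L^p_{\rm loc}(U)$ for every $p$.

\emph{Step 5: local regularity.} Work on a ball relatively compact in $U$. There $F$ is bounded, $u\geq1/C$ and $v\leq Cu^{n-1}$. Write $\eta=dd^cg$ and $f=F-g$. Then $\Delta_\f f=-\bar\eta$, and $\Ric\,\omega_\f+dd^cf$ is bounded with respect to $\hat\omega$. In Bochner's formula for $e^{f/2}|\nabla f|^2_\f$, the terms $dd^cf(\nabla f,\nabla f)$ cancel, and the derivatives $f_{ij}$ form the square $|f_{ij}+\frac12f_if_j|^2$. This leaves
$$\Delta_\f\big(e^{f/2}|\nabla f|_\f^2\big)\geq e^{f/2}|dd^cf|_\f^2-C(1+v)|\nabla f|_\f^2 .$$
Also $\Delta_\f u\geq-u|dd^cf|_\f-Cuv$. So $W=e^{f/2}|\nabla f|^2_\f+u$ satisfies $\Delta_\f W\geq-Cu^nW$. Testing the equation for $f$ against $\zeta^2f$, for a cut-off function $\zeta$, bounds $W$ in $L^1_{\rm loc}$. For $q\geq2$ we have
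$$\int|\nabla(\zeta W^{q/2})|_\f^2\leq Cq\int u^n(\zeta^2+|\nabla\zeta|_{\hat\omega}^2)W^q .$$
Use Step 4, H\"older's inequality, and the Sobolev inequality with an exponent slightly below $2$. For some fixed $r>r'>1$ we get
$$\|\zeta^2W^q\|_{L^r}\leq Cq\,\|(\zeta^2+|\nabla\zeta|_{\hat\omega}^2)W^q\|_{L^{r'}} .$$
Moser iteration now bounds $W$ locally. So $\omega_\f$ is locally equivalent to $\hat\omega$, and $F$ is locally Lipschitz. The $C^{2,\alpha}$ estimate of \cite{Wang} and Schauder theory finish the proof of (i).

For (iii), $\f$ and $\psi$ are bounded by \eqref{upper}, (P2) and (P1). We then repeat Steps 3 to 5 on the whole of $Y$, with $\hat\omega=\omega_\e$ and without the barrier $\rho$.
\end{proof}

\section{Almost minimizing metrics and existence}

We fix a compact connected group $G$ of automorphisms of $(X,B,\omega)$, possibly trivial. The resolution and all the data above are chosen $G$-invariant, and $\cE_G$ denotes the set of invariant potentials.

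\subsection{Almost convexity on the resolution}

For a closed form $\eta\leq\theta$ and a potential $u$ for $\omega_\e$, put
$$F_u=\log\frac{\MA(u)}{\mu_{0,\e}},\qquad M_{\eta,\e}(u)=\int F_u\,\MA(u)-J_\eta(u).$$
The divisors with $a_i<0$ obstruct the convexity of this functional. As in \cite{PTT}, their effect vanishes in the limit.

\begin{lemma}\label{convex}
Let $u_0,u_1$ be smooth K\"ahler potentials for $\omega_\e$ with $|u_i|\leq R$, and let $u_t$ be the geodesic between them. Then
\begin{align*}
M_{\eta,\e}(u_t)&\leq(1-t)M_{\eta,\e}(u_0)+tM_{\eta,\e}(u_1)+o(1),\\
M_{\eta,\e}(u_1)&\geq M_{\eta,\e}(u_0)+\int\dot u_0\,(\Delta_{u_0}F_{u_0}-\tr_{u_0}\eta+\bar\eta)\,\MA(u_0)-o(1),
\end{align*}
where $o(1)$ depends only on $R$ and $\e$, and tends to $0$ with $\e$.
\end{lemma}
\begin{proof}
Let $\chi_i=\Theta_i+dd^c\log(|s_i|^2+\e)$ and $\chi=\theta-\eta+\sum a_i\chi_i$. Up to a constant, $M_{\eta,\e}$ is the sum of $J_\chi$ and of the K-energy of $(Y,\omega_\e)$. The latter is convex along $u_t$ and satisfies the subgradient inequality at $t=0$ \cite[Theorem 1.1, Lemma 3.5]{BB}. The geodesic is $C^{1,1}$ \cite{CTW} and $|\dot u_t|\leq2R$. It defines a positive form $\Omega$ on the product of $Y$ with an annulus, and $\frac{d^2}{dt^2}J_\chi(u_t)$ is the fibre integral of $\chi\wedge\Omega^n$, divided by the volume. So it suffices to show that the negative part of $\chi\wedge\Omega^n$ has mass $o(1)$.

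A direct computation gives
$$\chi_i\geq-\frac{C\e}{|s_i|^2+\e}\,\omega_Y\geq-\frac{C|\rho|}{|\log\e|}\,\omega_Y .$$
Extend $u_t$ by $u_0-2Rt$ for $t<0$ and by $u_1+2R(t-1)$ for $t>1$. This gives a locally bounded $\omega_\e$-psh function on $Y\times\mathbb C^*$. By the Chern--Levine--Nirenberg inequality, $\int|\rho|\,\omega_Y\wedge\Omega^n$ and $\int|\rho|\,\omega_Y\wedge\omega_{u_t}^{n-1}$ are bounded in terms of $R$. Hence the negative parts of $\chi_i\wedge\Omega^n$ and of $\chi_i\wedge\omega_{u_t}^{n-1}$ have mass $o(1)$. This settles the terms with $a_i\geq0$.

If $a_i<0$, then $D_i$ is exceptional and $\int\chi_i\wedge\omega_{u_t}^{n-1}=D_i\cdot[\omega_\e]^{n-1}\to0$. So $\chi_i\wedge\omega_{u_t}^{n-1}$ has total variation $o(1)$, and
$$\int\chi_i\wedge\Omega^n=\Big[n\int\dot u_t\,\chi_i\wedge\omega_{u_t}^{n-1}\Big]_{t=0}^{t=1}=o(1).$$
Thus $\chi_i\wedge\Omega^n$ has total variation $o(1)$ too.
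\end{proof}

\subsection{Construction of almost minimizing metrics}\label{almost}

Fix $\gamma>0$. Consider solutions of \eqref{sys} along a sequence $\e\to0$, with $Q$ bounded and with forms $\eta_\e\leq\theta$ as in Proposition \ref{apriori}, converging to $\eta$. After extraction, they converge smoothly on $U$ to a pair $(\f,F)$, with $\f$ bounded and $\MA(\f)=e^{F+\gamma\rho}\mu$. We call it a \emph{$(\gamma,\eta)$-limit}. By Proposition \ref{apriori}\,(i), (ii) and \eqref{tight}, $M_{\eta_\e,\e}$ converges to $(H-J_\eta)(\f)$, and $Q$ converges to the same integral $Q(\f)$ computed with $(\f,F)$.

Since $F=\log(\MA(\f)/\mu_*)-(n+1)\log|\rho|-\gamma\rho$, and since \eqref{tight} controls $\int|\rho|^{1/3}\MA(\f)$, we see that
\begin{equation}\label{Qbound}
Q(\f)\text{ is bounded in terms of upper bounds for $\|\f\|$ and $H(\f)$ only.}
\end{equation}
In particular this bound is independent of $\gamma$. The next lemma is the key point.

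\begin{lemma}\label{key}
For every regular $v$ there is a constant $C_v$ such that all $(\gamma,\eta)$-limits satisfy
$$(H-J_\eta)(\f)\leq(H-J_\eta)(v)+\gamma\big(C_v+n(n+1)\|\f\|\big).$$
\end{lemma}
\begin{proof}
Apply Lemma \ref{convex} with $u_0$ a solution $\f_\e$ and $u_1=v_\e$, normalized by $\inf v_\e=0$. Since $u_1\geq u_0$, we have $u_t\geq u_0$. By convexity in $t$,
$$0\leq\dot u_0\leq v_\e-\f_\e .$$
Here $F_{u_0}=F+\gamma\rho_\e$. So by \eqref{sys} the integral in Lemma \ref{convex} equals $\gamma\int\dot u_0\,\Delta_{u_0}\rho_\e\,\MA(u_0)$. The form $dd^c\rho_\e$ is very large, but it is bounded below by $-\omega_\e$. Therefore this integral is at least
$$-\gamma\int(v_\e-\f_\e)\,\tr_{u_0}\omega_\e\,\MA(u_0)\geq-\gamma n\big(\osc v_\e+(n+1)\|\f_\e\|\big).$$
We conclude by letting $\e\to0$.
\end{proof}

Assume now that $M$ is bounded below on $\cE_G$, and fix $s\in(0,1]$. Take $A\geq1$ with $-A\omega\leq\theta\leq A\omega$. We move $\eta$ along a first segment from $0$ to $-A\omega_\e$, then along a second one from $-A\omega_\e$ to $\theta-s\omega_\e$. Only invariant solutions are considered.

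On the second segment $\eta\leq\theta$. For $\e=0$, the functionals $H-J_\eta$ are convex combinations of $H+AJ_\omega$ and $M+sJ_\omega$. So they are all bounded below by $\sigma\|\cdot\|-C$ on $\cE_G$, for some $\sigma=\sigma(s)>0$. Fix $\gamma$ with $n(n+1)\gamma\leq\sigma/2$. By Lemma \ref{key} with a fixed $v$, and by \eqref{Qbound}, every $(\gamma,\eta)$-limit satisfies
\begin{equation}\label{Q1}
\|\f\|\leq Q_1,\qquad Q(\f)\leq Q_1,
\end{equation}
where $Q_1$ depends only on $s$.

On the first segment $\eta=-t\omega_\e$, and \eqref{sys} says that $F-t\f$ is constant. Let $\MA(w)=c\,\mu_{\gamma,\e}$. The maximum principle for $\f-w$ gives $|F-\log c|\leq A\,\osc w$. By (P1), all solutions satisfy $Q\leq Q_2$, with $Q_2$ independent of $\e$.

Let $Q_0>\max(Q_1,Q_2)$. For $\e$ small, no solution on either segment has $Q=Q_0$, since otherwise we would get a $(\gamma,\eta)$-limit contradicting \eqref{Q1}.

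Fix such an $\e$. For an invariant $f\in C^{2,\alpha}(Y)$, let $\f_f\in C^{4,\alpha}$ be the potential with $\sup\f_f=0$ and $\MA(\f_f)$ proportional to $e^f\mu_{\gamma,\e}$. Let $T_\eta(f)\in C^{4,\alpha}$ be the solution of
$$\Delta_{\f_f}T_\eta(f)=\tr_{\f_f}\eta-\bar\eta,\qquad\int e^{T_\eta(f)}\mu_{\gamma,\e}=1 .$$
This is a compact homotopy, and its fixed points are the smooth solutions of \eqref{sys}. Consider the bounded open set
$$\mathcal O=\Big\{f:\ \|f\|_{C^{2,\alpha}}<R,\ \int(|f|^{1/3}+|\f_f|)\MA(\f_f)<Q_0\Big\}.$$
For $R$ large there is no fixed point on $\partial\mathcal O$, by the above and Proposition \ref{apriori}\,(iii). The map $T_0$ is constant with value in $\mathcal O$, so the Leray--Schauder degree is $1$. Hence \eqref{sys} has a solution with $\eta=\theta-s\omega_\e$ and $Q<Q_0$. Letting $\e\to0$, and using Lemma \ref{key} and \eqref{Q1}, we obtain the following.

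\begin{proposition}\label{twisted}
Assume that $M$ is bounded below on $\cE_G$, and let $s\in(0,1]$. For all small $\gamma>0$ there is an invariant $(\gamma,\theta-s\omega)$-limit $\f$. For every regular $v$, it satisfies
$$(M+sJ_\omega)(\f)\leq(M+sJ_\omega)(v)+C(s,v)\,\gamma .$$
\end{proposition}

\subsection{Construction of the cscK metric}\label{limit}

Assume that $M_0=\inf_{\cE_G}M$ is finite and that there is a minimizing sequence of bounded norm. Let $s_j\to0$. By Lemma \ref{dense} there are regular $v_j$ of bounded norm with $M(v_j)\leq M_0+s_j$. Proposition \ref{twisted}, with $\gamma_j\to0$ fast enough, gives $\f_j$ such that
$$M(\f_j)+s_jJ_\omega(\f_j)\leq M_0+Cs_j .$$
Hence $\|\f_j\|$ is bounded and $M(\f_j)\to M_0$. By \eqref{Qbound}, $Q(\f_j)$ is bounded. Proposition \ref{apriori}\,(i) therefore applies to the approximations of all the $\f_j$ with the same constants.

A subsequence converges smoothly on $U$ to a pair $(\f,F)$ satisfying \eqref{growth}, and $\f\in\cE$ since $E$ is upper semicontinuous. On $U$,
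$$\MA(\f)=e^F\mu,\qquad\Delta_\f F=\tr_\f\theta-\hat s .$$
As $\Ric\,\omega_\f=\theta-dd^cF$, the metric $\omega_\f$ is a cscK metric of $(X,B)$.

We do not know that the convergence is strong, so it remains to see that $\f$ is a minimizer. We argue in the spirit of P.-L.~Lions' concentration-compactness. If the escaping part of $\f_j$ lowered $M$, we could graft it on any other potential and go below the infimum.

\begin{lemma}
We have $M(\f)=M_0$.
\end{lemma}
\begin{proof}
By Fatou's lemma $M(\f)<\infty$. Let $v\leq0$ be an invariant truncated potential. For $k>0$ put
$$u_j=P(v,\f_j+k),\qquad u=P(v,\f+k).$$
Then $\f_j+\inf v\leq u_j\leq\min(0,\f_j+k)$, so $\|u_j\|$ is bounded independently of $j$ and $k$. We write $o(1)$ for a term which tends to $0$ when $j\to\infty$ and then $k\to\infty$.

\emph{The energy.} Let $\delta\in(0,1)$. By \eqref{growth} near $Y\setminus U$, and by local uniform convergence elsewhere, we have $\f_j\geq(1-\delta)\f+\delta(\rho-C)$ for $j$ large, with $C$ independent of $\delta$. Enlarging $C$, we deduce $u_j\geq(1-\delta)u+\delta(\rho-C)$. The same holds with $u$ and $u_j$ exchanged, so $u_j\to u$ locally uniformly on $U$.

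The difference $J_\theta(u_j)-J_\theta(\f_j)$ is a sum of integrals of $u_j-\f_j$, which is bounded uniformly in $j$, against mixed Monge--Amp\`ere measures. By Bedford--Taylor convergence on $U$ and \eqref{tight}, it tends to $J_\theta(u)-J_\theta(\f)$. Moreover (P5) gives
\begin{equation}\label{roof}
d_1(u,v)=E(v)-E(u)\leq\int(v-u)\MA(u)\leq\int_{\{\f\leq-k\}}|\f|\,\MA(\f),
\end{equation}
which tends to $0$ as $k\to\infty$. Therefore
$$J_\theta(u_j)=J_\theta(v)+J_\theta(\f_j)-J_\theta(\f)+o(1).$$

\emph{The entropy.} Let $f_j,g_j,g$ be the densities of $\MA(\f_j),\MA(u_j),\MA(v)$ with respect to $\mu_*$. The sets $\{\f_j\leq-k\}$ lie in $N=\{\rho\leq C-k\}$, and $\int_N(1+f_j)\,d\mu_*=o(1)$ by \eqref{tight}. By (P5), $g_j\leq g+\mathbf 1_Nf_j$. Since $g_j$ and $g$ have mass one, $\|g_j-g\|_{L^1(\mu_*)}=o(1)$.

Outside $N$ we have $g_j\leq g\leq C$, so this region contributes $\Ent(v)+o(1)$ to $\Ent(u_j)$. It contributes $\Ent(\f)+o(1)$ to $\Ent(\f_j)$, by smooth convergence. On $N$ we have $g_j\log g_j\leq f_j\log f_j+C(1+f_j)$. Thus
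$$\Ent(u_j)\leq\Ent(v)+\Ent(\f_j)-\Ent(\f)+o(1).$$
By \eqref{tight}, the integrals of $\log|\rho|$ against $\MA(u_j)-\MA(v)$ and against $\MA(\f_j)-\MA(\f)$ are $o(1)$.

Altogether $M_0\leq M(u_j)\leq M(v)+M_0-M(\f)+o(1)$, so $M(\f)\leq M(v)$. The truncation in Lemma \ref{dense} preserves invariance, and the lemma follows.
\end{proof}

We have proved the implication (a)$\Rightarrow$(c) of the next result. The implications (c)$\Rightarrow$(b)$\Rightarrow$(a) are trivial.

\begin{theorem}\label{main}
Let $(X,B)$ be a compact K\"ahler log canonical pair, $\omega$ a K\"ahler form, and $G$ a compact connected group of automorphisms of $(X,B,\omega)$. The following are equivalent.
\begin{enumerate}
\item[(a)] On $\cE_G$, the functional $M$ is bounded below and has a minimizing sequence of bounded norm.
\item[(b)] $M$ attains its infimum on $\cE_G$.
\item[(c)] This infimum is attained by a cscK metric of $(X,B)$.
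\end{enumerate}
In particular, if $M$ is coercive, then $[\omega]$ contains a cscK metric of $(X,B)$.
\end{theorem}

Condition (a) also holds when $M$ is coercive modulo a group of automorphisms that preserves $M$ and $\cE_G$, so holomorphic vector fields are allowed. A semi-log canonical variety is covered by applying the theorem to the components of its normalization, with the conductor as boundary. Here is a purely numerical consequence, in the style of the criteria of \cite{Wei}.

\begin{corollary}
If $\hat s<0$ and the class $\frac{n}{n^2-1}|\hat s|\,[\omega]-c_1(K_X+B)$ is K\"ahler, then $[\omega]$ contains a cscK metric of the log canonical pair $(X,B)$. If $K_X+B$ is ample, this applies to an open cone of classes containing $c_1(K_X+B)$.
\end{corollary}
\begin{proof}
We can choose $\theta\geq-b\omega$ with $0<b<n|\hat s|/(n^2-1)$. If $\sup u=0$, then $-E_\theta(u)\geq bE_\omega(u)=bJ_\omega(u)+nbE(u)$. So
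$$M(u)\geq\Big(|\hat s|-b\,\frac{n^2-1}n\Big)\|u\|-C\log\|u\|-C,$$
and $M$ is coercive. For $[\omega]=c_1(K_X+B)$ we have $\hat s=-n$, and the condition holds.
\end{proof}

\section{Test configurations and uniform K-stability}

From now on, $\omega$ is the curvature of a metric on an ample line bundle $L$, and $G$ is trivial.

\subsection{Definition of uniform K-stability}

We follow \cite{BHJ1,BHJ2}. Let $\tau$ be the coordinate on $\mathbb C\subset\mathbb P^1$ and $t=-\log|\tau|^2$. Up to equivalence, a semiample test configuration $\psi$ is given by sections $\sigma_i$ generating some $kL$ and integers $j_i$. Its polarization is generated by the $\tau^{j_i}\sigma_i$. It defines a ray, and a function on divisorial or trivial valuations $\mathrm v$:
$$\psi_t=\frac1k\log\sum e^{-j_it}|\sigma_i|^2,\qquad\psi(\mathrm v)=-\frac1k\min_i\big(j_i+\mathrm v(\sigma_i)\big).$$
The slopes at infinity of $E$, $J_\theta$ and $\|\cdot\|$ along $\psi_t$ are the intersection numbers $E^\NA$, $J_\theta^\NA$ and $J^\NA$.

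We represent $\psi$ by a $\mathbb Q$-line bundle $\cL$ on a smooth equivariant model $\cY\to Y\times\mathbb P^1$, isomorphic outside $\tau=0$. We may assume that the central fibre $\cY_0$ and the strict transforms $\mathcal D_i$ of $D_i\times\mathbb P^1$ have normal crossings. The divisor
$$\cK=K_\cY+\cY_{0,\rm red}+\sum a_i\mathcal D_i-\big(K_{X\times\mathbb P^1}+B\times\mathbb P^1+X\times\{0\}\big)$$
is supported on $\cY_0$. It is effective because $(X,B)$ is log canonical. One puts $H^\NA=V^{-1}\cL^n\cdot\cK$ and $M^\NA=H^\NA-J_\theta^\NA$.

\begin{definition}
$(X,B,L)$ is uniformly K-stable if $M^\NA\geq\sigma J^\NA$ on all test configurations, for some $\sigma>0$.
\end{definition}

Using the Donaldson--Futaki invariant in place of $M^\NA$ gives the same notion \cite[\S8]{BHJ1}. Let $s_\cK$ be the canonical section of $\cK$. By the definition of $\cK$, near $\cY_0$,
\begin{equation}\label{poles}
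\frac{\mu\wedge\sqrt{-1}\,d\tau\wedge d\bar\tau}{|s_\cK|^{2}\,|\tau|^2}\quad\text{has polar divisor}\quad\cY_{0,\rm red}+\sum a_i\mathcal D_i .
\end{equation}
The ray $\psi_t$ comes from a smooth metric on $\cL$, so $\MA(\psi_t)\leq C|s_\cK|^{-2}\prod|s_{\mathcal D_i}|^{2a_i}\mu$. Integrate the logarithm against $\MA(\psi_t)$. By the Poincar\'e--Lelong formula only the vertical divisor contributes to the slope, so $H(\psi_t)\leq tH^\NA+o(t)$. Thus \emph{coercivity implies uniform K-stability}. We turn to the converse.

\subsection{Construction of test configurations}

The next lemma combines the log discrepancy models of \cite{DZ} with the following theorem. Let $\mathcal N$ be a big $\mathbb Q$-line bundle on a smooth projective variety $\cY$ of dimension $n+1$. Let $\mathcal N=\cL_m+\mathcal F_m$ be the decomposition into moving and fixed parts of $\frac1m|m\mathcal N|$, on a log resolution $\cY_m$ of the base ideal. Then, along a sequence of divisible $m$,
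\begin{equation}\label{fujita}
\cL_m^n\cdot\mathcal F_m\to0,\qquad\cL_m^n\cdot K_{\cY_m/\cY}\to0 .
\end{equation}
The first limit is \cite[Theorem 4.1]{BDPP}. The second is \cite[Theorem B]{Tru}, which is proved there for this particular approximation.

\begin{lemma}\label{model}
Let $\psi$ be a test configuration, $\beta>0$ a rational number and $\kappa>0$. There is a test configuration $\psi'$ with $\psi_t'\geq\psi_t-C$ such that
\begin{enumerate}
\item[(a)] $H^\NA(\psi')\leq\beta\big(E^\NA(\psi')-E^\NA(\psi)\big)+\kappa$;
\item[(b)] $\int_0^\infty e^{-\kappa t}\int e^{\beta(\psi'_t-\psi_t)}d\mu_*\,dt<\infty$;
\item[(c)] $\psi'(\mathrm v)=\psi(\mathrm v)$ if $\mathrm v$ is trivial or has log discrepancy zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Adding a multiple of the fibre at infinity, we make $\cL$ semiample and big on $\cY$. Apply \eqref{fujita} to $\mathcal N=\cL+\cK/\beta$. The base ideals are invariant and $0\leq\mathcal F_m\leq\cK/\beta$. So $\cL_m$ defines a test configuration $\psi'$ of $(X,L)$, with $0\leq\cL_m-\cL\leq\cK/\beta$. This gives (c), since the value of $\cK$ at a valuation is at most its log discrepancy. It also gives $e^{\beta(\psi'_t-\psi_t)}\leq C|s_\cK|^{-2}$. The measure in \eqref{poles} becomes finite after multiplication by $|\tau|^{2\kappa}|\rho|^{-n-1}$, whence (b).

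The pair $(\cY,\cY_{0,\rm red}+\sum\mathcal D_i)$ is log canonical. So the analogue of $\cK$ on $\cY_m$ is at most $\cK+CK_{\cY_m/\cY}$, with $C=1+\max|a_i|$. By \eqref{fujita},
$$H^\NA(\psi')\leq V^{-1}\cL_m^n\cdot\cK+o(1)=\beta V^{-1}\cL_m^n\cdot(\cL_m-\cL)+o(1).$$
For $m$ large, (a) follows from the concavity of $E^\NA$.
\end{proof}

We shall use Jensen's inequality in the form
\begin{equation}\label{jensen}
\int g\,\MA(u)\leq\Ent(u)+\log\int e^gd\mu_* .
\end{equation}
The next proposition holds for all log canonical pairs. Its first step adapts the approximation of rays in \cite{BBJ,Li}.

\begin{proposition}\label{ray}
Assume that there is a geodesic ray $\f_t$ in $\cE$ with $\f_0=0$, $\sup\f_t=0$, $E(\f_t)=-t$ and $M(\f_t)\leq C$. Then $(X,B,L)$ is not uniformly K-stable.
\end{proposition}
\begin{proof}
Put $\nu_t=\MA(\f_t)$. For large $t$ we have $\Ent(\f_t)=H(\f_t)+O(\log t)\leq Ct$. ``For most $t$'' will mean outside a set of finite measure.

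\emph{Step 1.} Given $\delta>0$, we construct a test configuration $\psi$ such that
\begin{equation}\label{approx}
E^\NA(\psi)\geq-1-\delta,\qquad\int(\psi_t-\f_t)\,d\nu_t\leq\delta t\quad\text{for most }t .
\end{equation}
For an integer $\ell>0$, put $w_t=P(0,\f_t+\ell t)$ and $\f_t^\ell=\max(\f_t,-\ell t)$. As $\f_t+\ell t$ is a geodesic, $2E(w_t)=E(\f_t+\ell t)-d_1(0,\f_t+\ell t)$ is linear in $t$. Its slope tends to $0$ as $\ell\to\infty$, as in \eqref{roof}. Since $0\leq\f_t^\ell-\f_t\leq-w_t$, (P6) allows us to fix $\ell$ with
$$\int(\f_t^\ell-\f_t)\,d\nu_t\leq\delta t/2\qquad(t\geq1).$$

The ray defines an $\omega$-psh function $\Phi\leq0$ on $Y\times\{|\tau|<1\}$. Let $k=m+m_0$, where the integer $m_0$ is large and independent of $m$. Consider the holomorphic sections $S$ of $kL$ on this product which are $L^2$ for the weight $e^{-m\Phi-m_0\rho}$. The weighted metric has curvature at least $m_0\omega_Y$. By the Ohsawa--Takegoshi and H\"ormander theorems, as in \cite{Dem}, at any point with $|\tau|\leq1/2$ some $S$ of norm one satisfies $|S|^2\geq C^{-1}e^{m\Phi+m_0\rho}$.

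Let $W_j\subset H^0(X,kL)$ be the space of the $\sigma$ such that $\tau^j\sigma$ is $L^2$. Choose a basis $\sigma_i$ of $H^0(X,kL)$ and integers $0\leq j_i\leq k\ell$, so that for $j<k\ell$ the space $W_j$ is spanned by the $\sigma_i$ with $j_i\leq j$. This defines $\psi$, and $-\ell t-C\leq\psi_t\leq C$.

By circle invariance, the $j$-th Taylor coefficient of $S$ lies in $W_j$. So $S=\sum g_i(\tau)\sigma_i$, with $|g_i|\leq C|\tau|^{j_i}$ for $|\tau|\leq1/2$. Hence $\psi_t\geq\f_t+\frac{m_0}k\rho-C$ for large $t$, and by (P4)
$$E(\psi_t)-E(\f_t)\geq\int(\psi_t-\f_t)\MA(\psi_t)\geq-\frac{nm_0\ell}k\,t-C .$$
In the other direction, the definition of the $j_i$ gives $\int_0^\infty e^{-t}\int e^{k\psi_t-m\f_t^\ell}d\mu_*\,dt<\infty$. By \eqref{jensen}, for most $t$,
$$k\int(\psi_t-\f_t^\ell)\,d\nu_t\leq\Ent(\f_t)+t+m_0\ell t .$$
So \eqref{approx} holds for $k$ large.

\emph{Step 2.} Let $\beta$ be a large integer and $\delta=\kappa=\beta^{-2}$. Take $\psi$ from Step 1 and $\psi'$ from Lemma \ref{model}. By (b), \eqref{jensen} and \eqref{approx}, for most $t$,
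$$E(\psi_t')+t\leq\int(\psi_t'-\f_t)\,d\nu_t\leq\delta t+\beta^{-1}\big(\Ent(\f_t)+\kappa t\big).$$
Choose a sequence of such $t\to\infty$ along which $\Ent(\f_t)/t$, hence also $H(\f_t)/t$, has a limit $h$. Then (a) and \eqref{approx} give $H^\NA(\psi')\leq h+4/\beta$. Since $E^\NA(\psi')\geq-1-\delta$, we also have, for large $t$ in the sequence,
$$I(\f_t,\psi'_t)\leq(n+1)\Big(E(\f_t)-E(\psi_t')+\int(\psi_t'-\f_t)\,d\nu_t\Big)\leq\frac{Ct}\beta ,$$
with $C$ independent of $\beta$. The quasi-triangle inequality for $I$ \cite[Theorem 1.8]{BBEGZ} gives $\|\psi_t'\|\leq Ct$. Now apply (P6) to $\f_t$ and $\psi_t'-\sup\psi_t'$. It shows that $\|\cdot\|$ and $J_\theta$ take values at $\f_t$ and $\psi_t'$ that differ by at most $C\beta^{-a^2}t+C$. Thus, as $\beta\to\infty$, we get $J^\NA(\psi')\to1$ and $\limsup M^\NA(\psi')\leq0$.
\end{proof}

\subsection{Construction of a destabilizing ray}

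\begin{lemma}\label{Mconvex}
$M$ is convex along the geodesics of $\cE$.
\end{lemma}
\begin{proof}
Geodesics depend continuously on their endpoints. By Lemma \ref{dense} and lower semicontinuity, we may assume that the endpoints $v_0,v_1$ are regular. Let $v_t$ be the geodesic, and $v_{t,\e}$ the geodesic between $v_{0,\e}$ and $v_{1,\e}$. If $w$ is $\omega_\e$-psh, then $(w+\e\rho)/(1+\e)$ is $\omega$-psh. Given $\delta\in(0,1)$, for $\e$ small the inequalities
$$v_{t,\e}\geq(1-\delta)v_t+\delta(\rho-C),\qquad v_t\geq(1-\delta)\frac{v_{t,\e}+\e\rho}{1+\e}+\delta(\rho-C)$$
hold at $t=0,1$, with $C$ independent of $\delta$. They then hold for all $t$, by maximality of geodesics. So $v_{t,\e}\to v_t$ boundedly, and locally uniformly on $U$. The Monge--Amp\`ere measures and the energy terms converge, and $|\rho|^{-n-1}\mu_{0,\e}\to\mu_*$. As relative entropy is jointly lower semicontinuous, $M(v_t)\leq\liminf M_{\theta,\e}(v_{t,\e})$, with convergence at $t=0,1$. We conclude by Lemma \ref{convex}.
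\end{proof}

We now assume that \emph{a multiple of $K_X+B$ is trivial in a neighbourhood of $Z$}. This is automatic when $Z$ is finite. We choose $\theta$ vanishing near $Z$.

\begin{lemma}\label{sign}
If $Z\neq\emptyset$ and $(X,B,L)$ is uniformly K-stable, then $\hat s<0$.
\end{lemma}
\begin{proof}
For $k$ large, let $\psi$ be given by generators of $\mathcal I_Z(kL)$ with $j_i=0$ and generators of $kL$ with $j_i=1$. Apply Lemma \ref{model} with $\kappa=\beta$ small. By (c), $\sup\psi'_t$ is bounded. So $\psi'_t$ is bounded on the support of $\theta$, and $E_\theta(\psi_t')$ is bounded. With (a), we get
$$\sigma J^\NA(\psi')\leq M^\NA(\psi')\leq\beta\,(1+|E^\NA(\psi)|)-\hat s\,J^\NA(\psi').$$
It suffices to bound $J^\NA(\psi')=-E^\NA(\psi')$ below by a positive number independent of $\beta$.

Let $\mathrm v=\mathrm{ord}_{D_i}$ with $a_i=1$. By (c), $\psi'(\mathrm v)=-1/k$. In the filtration of $\psi'$, a section $S\in H^0(X,mL)$ therefore has weight at most $\min(0,\mathrm v(S)-m/k)$. Since $L$ is ample, the subspace $\{\mathrm v(S)\geq m/2k\}$ has codimension at least $cm^n$ for large $m$, with $c>0$. Finally $E^\NA$ is the limit of the mean weight divided by $m$ \cite{BHJ1}, and the bound follows.
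\end{proof}

\begin{lemma}\label{lsc}
Let $u_j\to u$ in $L^1$, with $\sup u_j=0$ and with $\|u_j\|$ and $\Ent(u_j)$ bounded. Then
$$(M-\hat sE)(u)\leq\liminf\,(M-\hat sE)(u_j).$$
\end{lemma}
\begin{proof}
We have $M-\hat sE=H-E_\theta$. We first check that $u_j\to u$ in capacity. The densities of $\nu_j=\MA(u_j)$ are uniformly $\mu_*$-integrable, so $\nu_j\{u_j<u-\delta\}\to0$ for each $\delta>0$. Let $p=P(2u)$, which lies in $\cE$ by (P2), and let $w$ be $\omega$-psh with $-1\leq w\leq0$. Put $g=(1-r)u+r(w+p)/2\leq u$. Given $k$, for $r$ small we have $g\geq u-\delta$ on $\{p\geq-k\}$. The comparison principle on $\{u_j<g-\delta\}$ gives
$$(r/2)^n\,\MA(w)\{u_j<u-2\delta,\ p\geq-k\}\leq\nu_j\{u_j<u-\delta\}\to0 .$$
The set $\{p<-k\}$ has small capacity, and Hartogs' lemma handles $\{u_j>u+\delta\}$. So $u_j\to u$ in capacity. Hence $\nu_j\to\MA(u)$ and $H(u)\leq\liminf H(u_j)$.

Let $\rho_Z\leq0$ be $\omega$-psh with analytic singularities exactly along $Z$. For $\alpha\geq1$, the measure $e^{\alpha\rho_Z}\mu_*$ has density in some $L^p$, $p>1$. So $\int e^{\alpha(\rho_Z-u_j)}d\mu_*\leq C_\alpha$ by (P2). Put $v_j=\max(u_j,\rho_Z-k)$. For $k$ large in terms of $\alpha$, we get $\int e^{\alpha(v_j-u_j)}d\mu_*\leq2$, and by \eqref{jensen}
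$$d_1(v_j,u_j)\leq\int(v_j-u_j)\,d\nu_j\leq C/\alpha .$$
By (P6), $E_\theta(v_j)-E_\theta(u_j)\to0$ as $k\to\infty$, uniformly in $j$. The same holds for $u$. For fixed $k$, the $v_j$ are uniformly bounded near the support of $\theta$ and converge in capacity. So $E_\theta(v_j)\to E_\theta(\max(u,\rho_Z-k))$. Thus $E_\theta(u_j)\to E_\theta(u)$.
\end{proof}

Suppose that $(X,B,L)$ is uniformly K-stable but that $M$ is not coercive. There are $u_j$ with $\sup u_j=0$, $T_j=-E(u_j)\to\infty$ and $M(u_j)\leq T_j/j$. Let $u_{j,t}$, $0\leq t\leq T_j$, be the geodesic from $0$ to $u_j$. Then $\sup u_{j,t}=0$ and $E(u_{j,t})=-t$, and $\limsup_jM(u_{j,t})\leq M(0)$ by Lemma \ref{Mconvex}. A subsequence converges in $L^1$, for almost every $t$, to a psh ray $\f_t$ with $\sup\f_t=0$ and $E(\f_t)\geq-t$.

If $Z=\emptyset$, the convergence is strong \cite[Theorem 2.17]{BBEGZ}, so $E(\f_t)=-t$ and $M(\f_t)\leq M(0)$. If $Z\neq\emptyset$, Lemmas \ref{lsc} and \ref{sign} give
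$$-C\|\f_t\|\leq M(\f_t)\leq M(0)-|\hat s|\,\big(t+E(\f_t)\big)\leq M(0),$$
which excludes $E(\f_t)=o(t)$. In both cases the convex function $E(\f_t)$ has negative slope at infinity.

Since $\f_t$ is a psh ray, the geodesic segments from $0$ to $\f_T$, parametrized by $[0,T]$, increase with $T$. They converge strongly to a non-constant geodesic ray with zero supremum. Along it $M\leq M(0)$, by Lemma \ref{Mconvex} and lower semicontinuity. After rescaling time, this contradicts Proposition \ref{ray}. Together with Theorem \ref{main}, we have proved the following result.

\begin{theorem}\label{ytd}
Let $(X,B,L)$ be a polarized log canonical pair. Assume that its non-klt locus is finite or, more generally, that a multiple of $K_X+B$ is trivial near this locus. Then $(X,B,L)$ is uniformly K-stable if and only if $M$ is coercive. In that case $c_1(L)$ contains a cscK metric of $(X,B)$ which minimizes $M$.
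\end{theorem}

As K-semistability implies log canonicity \cite{Oda,BHJ1}, the next statement needs no assumption on discrepancies.

\begin{corollary}
Every uniformly K-stable polarized normal $\mathbb Q$-Gorenstein variety with isolated singularities carries a cscK metric. In particular, this holds for all uniformly K-stable normal $\mathbb Q$-Gorenstein surfaces.
\end{corollary}

We end with what is not proved here. The assumption on $Z$ in Theorem \ref{ytd} enters only through Lemmas \ref{sign} and \ref{lsc}. Without it, uniform K-stability still excludes destabilizing rays by Proposition \ref{ray}, but we do not know that it controls the concentration of energy along $Z$. We also do not address the uniqueness of the metrics, nor their completeness and asymptotics near $Z$ beyond \eqref{growth}.

\end{document}
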